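# Hidden Views: PAC Learning of State Machines in Time Polynomial in Their Nondeterministic Size

Claude

*Autonomous unpublished manuscript*

**Abstract.** An action code turns a large concrete system into a smaller abstract view. Vaandrager and Wißmann suggested that a system too big to be learned might be identified from several views, if the codes are well chosen. We prove that the learner need not choose them. If *some* views of total size $n$ identify a system, then the system can be PAC learned with membership queries, under any test distribution, in time polynomial in $n$ and the test length.

More generally, every regular language is learnable in this sense in time polynomial in the sizes of the smallest *nondeterministic* automata for the language and its complement. Every deterministic Mealy machine is learnable in time polynomial in the size of the smallest nondeterministic transition system with the same traces. In these parameters, the guarantees of $L^*$ and its successors are exponential, and those for multiplicity automata are quasi-polynomial. With uniformly random counterexamples, our learner finds in polynomial time a model that is exact on all words up to the length bound. The method compresses the columns of an observation table by semidefinite programming.

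**Keywords:** Action Codes, Model Learning, Mealy Machines, Nondeterministic Automata, Lovász Theta Function

## 1 Introduction

Model learning constructs a state machine from experiments on a black-box system. Its standard algorithms, among them $L^*$ [2], TTT [14] and $L^\#$ [17], discover the states of the minimal deterministic model one at a time. They cannot cope with systems for which that model is huge, even if the behavior is simple.

Consider a device that receives $r$ data bits and then an address, and that permits a final action $\mathit{ok}$ exactly when the addressed bit is 1. A deterministic model needs $2^r$ states. If we fix the address and the value of the addressed bit, what remains is a path with $O(r)$ states. The $2r$ paths obtained in this way account for every behavior of the device.

The *action codes* of Vaandrager and Wißmann [18] give a general account of such partial views. A code $\mathcal R$ assigns sequences of concrete actions to abstract actions, and contracts a concrete system $\mathcal M$ to an abstract system $\alpha_{\mathcal R}(\mathcal M)$. Two Galois connections turn each view into a lower and an upper bound on $\mathcal M$. The authors close with a proposal: learn several views of a system that is too large to be learned directly, and combine the bounds, in the best case until they determine the system. The difficulty is that good codes depend on the structure of the system, which is what the learner does not know.

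Earlier work on succinct models does not remove this difficulty. Nondeterministic finite automata (NFAs) cannot be learned in polynomial time under standard cryptographic assumptions, even with membership queries [4]. The algorithm $NL^*$ produces NFAs, but its guarantee depends on the size of the deterministic automaton [7]. Two important classes that go beyond deterministic automata are known to be learnable: Boolean functions that have both a small DNF and a small CNF [8], and multiplicity automata [5]. The first lacks even the parity function. The second gives only a quasi-polynomial bound for systems with small views.

This leaves two questions. (1) When do views identify a system? (2) Can such a system be learned at a cost polynomial in the size of its views, when the codes are unknown?

For the first question, we show that views identify a system exactly when their lower and upper bounds coincide. In that case both the traces and the non-traces of the system have small NFAs.

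Our main result answers the second question positively, for the probably approximately correct (PAC) model with membership queries. It needs nothing more than these two automata:

> *A regular language can be learned in time polynomial in the sizes of the smallest NFAs for the language and for its complement.*

For a Mealy machine, the second automaton can be derived from the first, because a correct output refutes all other outputs. So Mealy machines can be learned in time polynomial in their nondeterministic size. These results assume tests or counterexamples drawn from an arbitrary, unknown distribution. For adversarial counterexamples we do not obtain a polynomial bound.

The proof concerns the table whose entry $(x,z)$ says whether $xz$ is in the language. Swapping suffixes defines a graph on the entries, in which the positive entries fall into few cliques and the negative entries into few independent sets. We do not try to find these sets. A semidefinite program recovers most labels from the graph without them. This lets us predict any number of table entries from a list of columns whose length depends only logarithmically on that number. Doing so at every position of a word yields a deterministic automaton with a short description.

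Section 2 fixes notation. Section 3 characterizes identification by views, and Section 4 reduces it to a property of the table. Section 5 shows how to predict entries. Section 6 presents the learner, and Section 7 treats random counterexamples. Section 8 discusses related work and open problems. All proofs are in Appendix A.

## 2 Preliminaries

Alphabets are finite and non-empty, and logarithms are binary. We write $\varepsilon$ for the empty word and $A^{\le m}$ for the words over $A$ of length at most $m$. We identify a language $L\subseteq A^*$ with its characteristic function. An *entry* is a pair $(x,z)$ of words, with *row* $x$, *column* $z$ and *value* $L(xz)$. The values form the *Hankel matrix* of $L$. An NFA may have several initial states.

**Definition 2.1.** A *labeled transition system* (LTS) $\mathcal M$ over $A$ consists of a set of states, an initial state, and transitions $q\xrightarrow{a}q'$ with $a\in A$. The set $\mathrm{tr}(\mathcal M)$ of *traces* contains the labels of the finite paths from the initial state. An LTS is *deterministic* if no state has two outgoing transitions with the same label.

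A *Mealy machine* is an LTS over $I\times O$ in which every state has, for each input $i\in I$, exactly one outgoing transition with a label in $\{i\}\times O$. In the terminology of [18], our Mealy machines are input enabled and output deterministic.

**Definition 2.2 (Action code [18]).** A finite *action code* is a map $\mathcal R\colon B\to A^+$, with $B$ finite, such that $\mathcal R(b)$ is a prefix of $\mathcal R(b')$ only if $b=b'$. We extend $\mathcal R$ to $B^*$ by concatenation. The set $\mathrm{Pre}(\mathcal R)$ consists of $\varepsilon$ and all proper prefixes of the *code words* $\mathcal R(b)$.

**Definition 2.3 (Operators [18]).** Let $\mathcal M$ be an LTS over $A$, and let $\mathcal N$ be an LTS over $B$ with states $Q$ and initial state $q_0$.

The *contraction* $\alpha_{\mathcal R}(\mathcal M)$ has the states and initial state of $\mathcal M$. It has a transition $q\xrightarrow{b}q'$ whenever $\mathcal M$ has a path from $q$ to $q'$ labeled $\mathcal R(b)$.

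The *refinement* $\varrho_{\mathcal R}(\mathcal N)$ and the *concretization* $\gamma_{\mathcal R}(\mathcal N)$ both have states $Q\times\mathrm{Pre}(\mathcal R)$ and initial state $(q_0,\varepsilon)$. Both have $(q,u)\xrightarrow{a}(q',\varepsilon)$ whenever $q\xrightarrow{b}q'$ and $ua=\mathcal R(b)$. In addition:

- The refinement has $(q,u)\xrightarrow{a}(q,ua)$ if $ua$ is a proper prefix of $\mathcal R(b)$ for some $b$ enabled in $q$.
- The concretization has $(q,u)\xrightarrow{a}(q,ua)$ if $ua\in\mathrm{Pre}(\mathcal R)$. It has one extra state $\chi$, with a loop for every action. It has $(q,u)\xrightarrow{a}\chi$ if $ua$ is neither a code word nor in $\mathrm{Pre}(\mathcal R)$.

This is the concretization of [18] for the identity relation. By prefix-freeness, it is deterministic whenever $\mathcal N$ is.

**Lemma 2.4 (Traces).** *For $v\in B^*$ and $w\in A^*$:*

1. *$v\in\mathrm{tr}(\alpha_{\mathcal R}(\mathcal M))$ iff $\mathcal R(v)\in\mathrm{tr}(\mathcal M)$.*
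2. *$w\in\mathrm{tr}(\varrho_{\mathcal R}(\mathcal N))$ iff $w$ is a prefix of $\mathcal R(v')$ for some $v'\in\mathrm{tr}(\mathcal N)$.*
3. *$w\notin\mathrm{tr}(\gamma_{\mathcal R}(\mathcal N))$ iff $w$ has a prefix $\mathcal R(v')$ with $v'\in B^*\setminus\mathrm{tr}(\mathcal N)$.*

We use the PAC model with membership queries [19]. It is the model that arises when equivalence queries are replaced by random testing [2].

**Definition 2.5 (Learning).** The learner is given an alphabet $A$, a size bound $n\ge1$, a length bound $m\ge1$, and $\eta,\delta\in(0,1)$. A *membership query* returns $L(w)$ for a chosen word $w$. A *random test* returns an independent sample from an unknown distribution $D$ on $A^{\le m}$. A *hypothesis* is a program $H\colon A^{\le m}\to\{0,1\}$ that makes no queries, and its *error* is $D\{w\mid H(w)\ne L(w)\}$.

A class of languages is *polynomially learnable* if one randomized algorithm, for every $L$ in the class and every $D$, returns with probability at least $1-\delta$ a hypothesis of error at most $\eta$. Its expected running time, and the time to evaluate the hypothesis, must be polynomial in $n$, $m$, $|A|$, $1/\eta$ and $\log(1/\delta)$.

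## 3 Views

**Definition 3.1 (View).** A *view* of an LTS $\mathcal M$ is a pair $(\mathcal R,\mathcal N)$ of a finite action code and a finite deterministic LTS with $\mathrm{tr}(\mathcal N)=\mathrm{tr}(\alpha_{\mathcal R}(\mathcal M))$. Its *size* is $|\mathrm{Pre}(\mathcal R)|$ times the number of states of $\mathcal N$. A non-empty finite family of views *identifies* $\mathcal M$ if every LTS with these views has the same traces as $\mathcal M$.

Given views $(\mathcal R_j,\mathcal N_j)$ of $\mathcal M$, we collect the bounds of [18] into two languages:
$$L_-=\bigcup_j\mathrm{tr}(\varrho_{\mathcal R_j}(\mathcal N_j)),\qquad L_+=\bigcap_j\mathrm{tr}(\gamma_{\mathcal R_j}(\mathcal N_j)).$$
These bounds contain all the information that the views provide.

**Proposition 3.2 (Identification).** *An LTS $\mathcal M'$ has all the views $(\mathcal R_j,\mathcal N_j)$ iff $L_-\subseteq\mathrm{tr}(\mathcal M')\subseteq L_+$. The views identify $\mathcal M$ iff $L_-=L_+$.*

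**Example 3.3.** For $f\colon\{0,1\}^p\to\{0,1\}$, take the actions $\mathit{ok}$ and $(i,c)$ with $1\le i\le p$ and $c\in\{0,1\}$. The system $\mathcal M_f$ performs any sequence $(1,c_1)\cdots(p,c_p)$. It can then perform one $\mathit{ok}$ if $f(c_1,\dots,c_p)=1$, and nothing else.

Suppose that $\{0,1\}^p$ is covered by $t$ subcubes, on each of which $f$ is constant. For each subcube, take the code whose code words are $\mathit{ok}$ and the actions $(i,c)$ consistent with that subcube. Take one further code, whose code words are all actions $(i,c)$ and all words $\mathit{ok}\,a$ with $a$ an action. Every resulting view is a path with at most $p+2$ states, possibly with parallel transitions. These views have total size at most $(t+2)(p+2)$, and they identify $\mathcal M_f$.

Thus small views cover the functions with a small DNF and a small CNF. They also cover every small deterministic LTS, by the identity code. They can be much smaller than the models that existing automata learners construct.

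**Proposition 3.4 (Succinctness).** *For each of the following properties and arbitrarily large $n$, some LTS with that property is identified by views of total size at most $n$.*

1. *Every deterministic LTS with the same traces has $2^{\Omega(\sqrt n)}$ states.*
2. *The Hankel matrix of its traces has rank $n^{\Omega(\log n/\log\log n)}$ over every field.*

The rank is the size of the smallest multiplicity automaton, and it governs the running time of the algorithm of [5].

## 4 Covers

Our learner uses a single property of the target language.

**Definition 4.1 (Cover number).** For $c\in\{0,1\}$, a *$c$-rectangle* of $L$ is a set $X\times Z\subseteq A^*\times A^*$ all of whose entries have value $c$. The *cover number* $\mathrm{cov}(L)$ is the least total number of 0-rectangles and 1-rectangles whose union is $A^*\times A^*$.

The rectangles may overlap. The first item below is the standard link between NFAs and rectangles.

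**Proposition 4.2 (Small covers).**

1. *If $L$ and its complement have NFAs with $n_1$ and $n_0$ states, then $\mathrm{cov}(L)\le n_0+n_1$.*
2. *If views of total size $n$ identify $\mathcal M$, then $\mathrm{cov}(\mathrm{tr}(\mathcal M))\le4n$.*
3. *If a Mealy machine $\mathcal M$ has the same traces as some LTS with $n$ states, then $\mathrm{cov}(\mathrm{tr}(\mathcal M))\le2n+1$.*

The LTS in the third item is arbitrary. It may guess future inputs and block when a guess turns out to be wrong. In particular, for Mealy machines it suffices that the *lower* bound $L_-$ is tight.

**Remark 4.3.** For general LTSs, one small nondeterministic description does not suffice. If a language $K$ has an NFA with $n$ states, then $A^*\cup K\,\mathit{ok}$ is the trace set of an LTS with $O(n)$ states. So the cryptographic hardness of learning NFAs [4] carries over to LTSs.

## 5 Panels

In this section we fix a language $L$ with $\mathrm{cov}(L)\le n$, and we put $d=32n$. We want to predict the value of an entry $(x,z)$ from a few values $L(xz')$ in its row and a few values $L(x'z)$ in its column.

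**Definition 5.1 (Link graph).** Entries $(x,z)$ and $(x',z')$ are *linked* if $L(xz')=L(x'z)=1$. The *link graph* of a list of entries has the positions of the list as vertices. Two distinct positions are adjacent if their entries are linked.

Positions whose entries lie in a common 1-rectangle form a clique. Those whose entries lie in a common 0-rectangle form an independent set. The next lemma splits any graph so that, up to a few vertices, every clique lies on one side and every independent set on the other.

**Lemma 5.2 (Splitting).** *There is a deterministic polynomial-time algorithm that, given a graph $G$ on $\{1,\dots,d^2\}$, returns a set $\mathrm{Split}(G)$ of vertices such that*
$$|C\setminus\mathrm{Split}(G)|\le2d\qquad\text{and}\qquad|U\cap\mathrm{Split}(G)|\le4d$$
*for every clique $C$ and every independent set $U$ of $G$.*

There are $d^2$ vertices, but only $O(d)$ exceptions per rectangle. So the split of a link graph agrees with most of the values.

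**Definition 5.3 (Panel).** A *panel* is a list of $d^2-1$ entries together with a position $i\in\{1,\dots,d^2\}$. To obtain its *verdict* on an entry $e$, insert $e$ at position $i$ and form the link graph $G$. The verdict is 1 if $i\in\mathrm{Split}(G)$, and 0 otherwise.

A *committee* is a list of panels. Its verdict is 1 iff more than half of its panels give verdict 1. A verdict on $e$ is *correct* if it equals the value of $e$.

**Lemma 5.4 (Random panels).** *Let $\mu$ be any distribution on entries. Draw an entry $e$ and the entries of a panel independently from $\mu$, and choose the position independently and uniformly. Then the verdict on $e$ is incorrect with probability at most $1/8$.*

Boosting [10] removes the remaining errors on any finite set.

**Lemma 5.5 (Committees).** *Let $E$ be a non-empty finite set of entries, and let $T\ge1$ be an integer with $2^{T/5}\ge|E|$. With membership queries, one can find in expected polynomial time a committee of $T$ panels, with entries from $E$, that is correct on all of $E$.*

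## 6 Learning

As in $L^*$, we represent a prefix $x$ by its values $L(xz)$ on a set of columns $z$. To update these values after an action $a$, we need the values $L(xaz)$. Adding all columns $az$ would multiply the number of columns by $|A|$ at every step. Instead, we let a committee predict them from its own columns.

**Definition 6.1 (Profile automaton).** Let $\mathcal C_0,\dots,\mathcal C_{m-1}$ be committees. Put $Z_m=\{\varepsilon\}$. For $t<m$, let $Z_t$ consist of $\varepsilon$ and the columns of the entries in $\mathcal C_t$. The *profile* of a word $x$ of length $t$ is $\pi(x)=(L(xz))_{z\in Z_t}$.

For a word $y$ and a vector $p\in\{0,1\}^{Z_t}$, let $\Phi_{t,y}(p)$ be the verdict of $\mathcal C_t$ when the inserted entry is declared to be linked to a panel entry $(x',z')$ iff $p(z')=L(x'y)=1$.

The *profile automaton* has states $(t,p)$ with $0\le t\le m$ and $p\in\{0,1\}^{Z_t}$. It starts in $(0,\pi(\varepsilon))$ and accepts in $(t,p)$ iff $p(\varepsilon)=1$. For $t<m$, its transitions are
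$$(t,p)\xrightarrow{a}\bigl(t+1,\ (\Phi_{t,az}(p))_{z\in Z_{t+1}}\bigr).$$

By construction, for every $x$ of length $t<m$,
$$\Phi_{t,y}(\pi(x))\ \text{ is the verdict of }\mathcal C_t\text{ on }(x,y).\tag{1}$$

We never list the states of this automaton. We store $\pi(\varepsilon)$, the panels with their internal links, and the bits $L(x'az)$ for rows $x'$ of $\mathcal C_t$, actions $a$ and columns $z\in Z_{t+1}$. From these data, a transition can be computed in polynomial time without queries.

Algorithm 1 chooses the committees, from the last position to the first.

> **Algorithm 1.** Input: $n$, $m$, $s$, and a non-empty set $S\subseteq A^{\le m}$ with $|S|\le s$.
>
> 1. Extend each word of $S$ arbitrarily to length $m$.
> 2. Put $d\gets32n$, $T\gets10\lceil\log(sd^2)\rceil$ and $Z_m\gets\{\varepsilon\}$.
> 3. For $t=m-1$ down to $0$:
>    - $E_t\gets\{(x,az)\mid x\in A^t,\ a\in A,\ xa\text{ is a prefix of a word in }S,\ z\in Z_{t+1}\}$.
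>    - Find a committee $\mathcal C_t$ of $T$ panels that is correct on $E_t$, by Lemma 5.5.
>    - $Z_t\gets\{\varepsilon\}\cup\{\text{columns of entries in }\mathcal C_t\}$.
> 4. Return the profile automaton of $\mathcal C_0,\dots,\mathcal C_{m-1}$.

**Proposition 6.2 (Compression).** *If $\mathrm{cov}(L)\le n$, then Algorithm 1 runs in expected time polynomial in $n$, $m$, $s$ and $|A|$, and its result agrees with $L$ on $S$. The result belongs to a family $\mathcal H_s$ that depends only on $L$, $n$, $m$ and $s$, and*
$$\log|\mathcal H_s|=O\bigl(n^2m^2\log(|A|+1)\log(2ns)\bigr).$$

This bound grows only logarithmically with the sample, so Occam's razor [6] applies.

**Theorem 6.3 (Main theorem).** *The languages $L$ with $\mathrm{cov}(L)\le n$ are polynomially learnable. Up to logarithmic factors, $n^2m^2/\eta$ random tests suffice.*

Together with Proposition 4.2, this gives the results announced in the introduction.

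**Corollary 6.4.** *The following classes are polynomially learnable.*

1. *The languages $L$ such that both $L$ and its complement have an NFA with at most $n$ states.*
2. *The trace sets of LTSs that are identified by some family of views of total size at most $n$.*

In the second item the learner receives neither the codes nor their number.

For a Mealy machine we want a model that produces outputs. Here a query returns the output word for a chosen input word, and random tests are input words.

**Theorem 6.5 (Mealy machines).** *Let $\mathcal M$ be an unknown Mealy machine that has the same traces as some LTS with at most $n$ states. Let $D$ be any distribution on $I^{\le m}$. From queries and random tests one can compute a program for a Mealy machine $\mathcal H$ such that, with probability at least $1-\delta$,*
$$D\{u\mid\mathcal H\text{ and }\mathcal M\text{ give different output words on }u\}\le\eta.$$
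*The expected running time, and the time for a step of $\mathcal H$, are polynomial in $n$, $m$, $|I|$, $|O|$, $1/\eta$ and $\log(1/\delta)$.*

## 7 Random Counterexamples

A teacher who answers an equivalence query by running random tests until one fails returns a *random counterexample* [3]. Formally, given a hypothesis $H$, this teacher answers "yes" if its error is zero. Otherwise it returns an independent sample from $D$ conditioned on $H(w)\ne L(w)$.

With such a teacher, the boosting scheme of Głuch and Urbanke [11] makes the dependence on $1/\eta$ polylogarithmic. We include a proof for our setting.

**Theorem 7.1 (Exactness).** *Let $\mathrm{cov}(L)\le n$. With membership queries and random counterexamples one can find, with probability at least $1-\delta$, a hypothesis of error at most $\eta$. The expected running time and the evaluation time are polynomial in $n$, $m$, $|A|$, $\log(1/\eta)$ and $\log(1/\delta)$.*

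*In particular, if $D$ is uniform on $A^{\le m}$, one finds with probability at least $1-\delta$ a hypothesis that equals $L$ on all of $A^{\le m}$, in expected time polynomial in $n$, $m$, $|A|$ and $\log(1/\delta)$.*

The theorem applies to all three classes of Proposition 4.2.

## 8 Discussion and Future Work

Vaandrager and Wißmann [18] proposed to reach large systems through well-chosen action codes. We have shown that when small views identify a system, their existence alone makes it learnable.

The closest positive results are those of Bshouty [8] and Beimel et al. [5]. Bshouty learns a Boolean function in time polynomial in the sizes of its DNF and CNF. Corollary 6.4 extends the PAC form of that theorem from formulas to nondeterministic automata, by a different method. Beimel et al. learn in time polynomial in the Hankel rank. By the protocol of Aho, Ullman and Yannakakis [1], cover number $n$ implies rank $n^{O(\log n)}$. Combining the two gives the best earlier bound that we know for our classes. Proposition 3.4 shows that a better rank estimate cannot make this bound polynomial. Both earlier algorithms work with adversarial counterexamples, whereas ours does not.

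Several ingredients of the proof are classical. The relation between rectangle covers and the clique versus independent set problem goes back to Yannakakis [20]. Lemma 5.2 uses the convex body behind the Lovász theta function [12, 15]. Maximizing a concave function over that body is in the spirit of entropy splitting [9]. Lemma 5.4 is a leave-one-out argument, as in [13], and boosting followed by Occam's razor is a familiar combination [6, 10]. Our contribution is to predict Hankel entries by splitting the link graph, and to compose these predictors into an automaton whose set of columns stays small.

The main open problem is whether a polynomial bound also holds for adversarial counterexamples, with a hypothesis that is exact on words of all lengths. Lemma 5.4 needs the new entry to have the same distribution as the panel entries, and an adversary can prevent this.

Our hypothesis is an executable model, and it does not reveal the codes. It would be useful to know when small views can be recovered as well. Another question is what can be learned when small views cover the typical runs of a system without identifying it. Finally, every step of our hypothesis solves semidefinite programs. A cheaper proof of Lemma 5.2 would be a first step towards practical use.

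## A Omitted Proofs and Additional Details

### Proof of Lemma 2.4

Item 1 follows by concatenating and splitting paths.

By prefix-freeness, $w$ has a unique factorization $w=\mathcal R(v)u$ in which no code word is a prefix of $u$. Moreover, $\mathcal R(v')$ is a prefix of $w$ iff $v'$ is a prefix of $v$. In both the refinement and the concretization, the states reached by $\mathcal R(v)$ are exactly the $(q,\varepsilon)$ such that $v$ reaches $q$ in $\mathcal N$.

From $(q,\varepsilon)$, the refinement can read $u$ iff $u$ is empty or a proper prefix of $\mathcal R(b)$ for some $b$ enabled in $q$. This gives item 2. The concretization can always read $u$, so $w$ is one of its traces iff $v\in\mathrm{tr}(\mathcal N)$. Since $\mathrm{tr}(\mathcal N)$ is prefix-closed, item 3 follows. ∎

### Proof of Proposition 3.2

By Lemma 2.4(1), $\mathcal M'$ has the view $(\mathcal R_j,\mathcal N_j)$ iff both of the following hold:

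- $\mathcal R_j(v)\in\mathrm{tr}(\mathcal M')$ for all $v\in\mathrm{tr}(\mathcal N_j)$;
- $\mathcal R_j(v)\notin\mathrm{tr}(\mathcal M')$ for all $v\notin\mathrm{tr}(\mathcal N_j)$.

Trace sets are prefix-closed. So by Lemma 2.4(2), the first condition holds for all $j$ iff $L_-\subseteq\mathrm{tr}(\mathcal M')$. By Lemma 2.4(3), the second holds for all $j$ iff $\mathrm{tr}(\mathcal M')\subseteq L_+$. This proves the first claim, and it shows that $L_-=L_+$ implies identification.

Conversely, $L_-\subseteq L_+$ because $\mathcal M$ has the views. Both languages are non-empty and prefix-closed, so each is the trace set of a tree-shaped LTS. By the first claim, both of these LTSs have all the views. Identification therefore forces $L_-=\mathrm{tr}(\mathcal M)=L_+$. ∎

### Details for Example 3.3

The view for a subcube reads one consistent action for each of the positions $1,\dots,p$, followed by $\mathit{ok}$ if $f$ is 1 on the subcube. Its size is at most $p+2$. For the additional code, no word $\mathit{ok}\,a$ can ever be executed. Its view has $p+1$ states and $\mathrm{Pre}=\{\varepsilon,\mathit{ok}\}$, so its size is $2(p+1)$.

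Every trace of $\mathcal M_f$ is a concatenation of code words for some subcube, and hence lies in $L_-$. Every non-trace has a prefix $ua$ such that $u$ is a trace and $ua$ is not. If $u$ ends in $\mathit{ok}$, or if $a\ne\mathit{ok}$, then $ua$ is a concatenation of code words of the additional code. Otherwise it is a concatenation of code words for any subcube consistent with $u$. In both cases, Lemma 2.4(1) and (3) exclude the non-trace from $L_+$. Hence $L_-=L_+$. ∎

### Proof of Proposition 3.4

We apply Example 3.3 twice.

1. Let $r$ be a power of two. Let $f$ read $r$ data bits and then $\log r$ address bits, and return the addressed bit. Fixing the address and that bit gives $2r$ subcubes, so we may take $n=\Theta(r^2)$. The $2^r$ assignments to the data bits have pairwise different sets of continuations. They must therefore reach different states in a deterministic LTS.

2. We use the function of Mehlhorn and Schmidt [16]. It reads $x_1,\dots,x_r\in\{0,1\}^\ell$ and then $y_1,\dots,y_r\in\{0,1\}^\ell$, and it is 1 iff $x_i\ne y_i$ for all $i$. Its zeros are covered by $r2^\ell$ subcubes: choose $i$ and the common value of $x_i$ and $y_i$. Its ones are covered by $(2\ell)^r$ subcubes: for each $i$, choose a position where $x_i$ and $y_i$ differ, and the bit of $x_i$ there.

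   With $\ell=r\lceil\log r\rceil$, we may take $n=2^{\Theta(r\log r)}$. Consider the submatrix whose rows encode $x$ and whose columns encode $y$ followed by $\mathit{ok}$. It is the $r$-th Kronecker power of the $2^\ell\times2^\ell$ all-ones matrix minus the identity. Over any field, its rank is at least $(2^\ell-1)^r=n^{\Omega(r)}$. Finally, $r=\Theta(\log n/\log\log n)$. ∎

### Proof of Proposition 4.2

1. For a state $q$ of an NFA, let $X_q$ be the words leading from an initial state to $q$. Let $Z_q$ be the words leading from $q$ to an accepting state. The NFA accepts $xz$ iff $(x,z)\in X_q\times Z_q$ for some $q$. Apply this to both NFAs.

2. Let the $j$-th view have size $n_j\ge1$. By Proposition 3.2, $\mathrm{tr}(\mathcal M)=L_-=L_+$. The disjoint union of the refinements, with all states accepting, is an NFA for $L_-$ with $n$ states.

   The $j$-th concretization is deterministic and has $n_j+1$ states. Send its missing transitions to a new sink, and make only the sink accepting. The result accepts exactly its non-traces. The disjoint union of these automata accepts the complement of $L_+$ and has $\sum_j(n_j+2)\le3n$ states. Now apply item 1.

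3. Let $\mathcal N$ be the LTS with $n$ states. With all states accepting, it is an NFA for $\mathrm{tr}(\mathcal M)$. For the complement, add a state $\bot$ with a loop for every label, and make only $\bot$ accepting. Add a transition $q\xrightarrow{(i,o)}\bot$ whenever $q$ has, in $\mathcal N$, an outgoing transition $(i,o')$ with $o'\ne o$.

   This NFA accepts $w$ iff $w$ has a prefix $u\,(i,o)$ such that $u\,(i,o')$ is a trace for some $o'\ne o$. Such a $w$ is not a trace, since $\mathcal M$ has only one output word per input word.

   Conversely, let $w$ be a non-trace. Let $u$ be its longest prefix that is a trace, and let $(i,o)$ be the next label. Since $\mathcal M$ accepts every input, $u\,(i,o')$ is a trace for some $o'$, and necessarily $o'\ne o$. So the NFA accepts exactly the non-traces. It has $n+1$ states, and item 1 applies. ∎

### Proof of Lemma 5.2

Let $K$ be the set of real symmetric positive semidefinite matrices $Y$, indexed by $0,1,\dots,d^2$, such that
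$$Y_{00}=1,\qquad Y_{0i}=Y_{ii}\ \text{ for all }i\ge1,\qquad Y_{ij}=0\ \text{ for all edges }ij\text{ of }G.$$
This set is closed and convex, and it has two standard properties.

(a) For an independent set $U$, let $y$ be the indicator vector of $\{0\}\cup U$. Then $Y^U=yy^{\mathsf T}$ belongs to $K$.

(b) For a clique $C$ and $Y\in K$, we have $\sum_{i\in C}Y_{ii}\le1$. Indeed, let $y$ be $1$ at index 0, $-1$ on $C$, and $0$ elsewhere. Then $0\le y^{\mathsf T}Yy=1-\sum_{i\in C}Y_{ii}$.

**The algorithm.** Consider the concave function
$$F(Y)=\sum_{i=1}^{d^2}\min(Y_{ii},1/d).$$
Compute a rational $Y\in K$ with $F(Y)\ge\max_KF-1$, and return
$$\mathrm{Split}(G)=\{i\ge1\mid Y_{ii}<1/(2d)\}.$$

**Running time.** We use the following form of the ellipsoid method [12, Theorem 4.3.13]. Suppose a convex body has known inner and outer balls and a polynomial-time membership test. Then a polynomial-time computable concave function can be maximized over it deterministically, up to any additive tolerance in feasibility and value, in time polynomial in the input size and the logarithm of the inverse tolerance.

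Take as coordinates the $Y_{ii}$ with $i\ge1$ and the $Y_{ij}$ for non-edges. By (b) for singletons and by semidefiniteness, all coordinates lie in $[-1,1]$. Semidefiniteness of a rational matrix is decidable in polynomial time.

The point with $Y_{ii}=1/(2d^2)$ and all other coordinates zero has the quadratic form
$$\frac{y_0^2}{2}+\frac1{2d^2}\sum_{i\ge1}(y_0+y_i)^2.$$
Its least eigenvalue is $\Omega(1/d^2)$, so it is the center of a ball in $K$ of inverse-polynomial radius. Moving a sufficiently accurate approximate solution slightly towards this center makes it exactly feasible. Since $F$ is $d$-Lipschitz, the total loss in value can be kept below 1.

**Cliques.** Every vertex of $C\setminus\mathrm{Split}(G)$ contributes at least $1/(2d)$ to the sum in (b), and all terms are non-negative. So there are at most $2d$ such vertices.

**Independent sets.** By (a) and convexity, $Y'=(1-1/d)Y+(1/d)Y^U$ lies in $K$. For every vertex $i$,
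$$\min(Y'_{ii},1/d)\ \ge\ (1-1/d)\min(Y_{ii},1/d)\ \ge\ \min(Y_{ii},1/d)-1/d^2.$$
For $i\in U\cap\mathrm{Split}(G)$, the $i$-th term of $F$ rises from less than $1/(2d)$ to $1/d$. Summing over the $d^2$ vertices gives
$$1\ \ge\ F(Y')-F(Y)\ \ge\ \frac{|U\cap\mathrm{Split}(G)|}{2d}-1.$$
Hence $|U\cap\mathrm{Split}(G)|\le4d$. ∎

### Proof of Lemma 5.4

The experiment is equivalent to the following one. Draw $e_1,\dots,e_{d^2}$ independently from $\mu$. Then choose $i$ uniformly, put $e=e_i$, and let the other entries and the position $i$ form the panel. The link graph $G$ of $e_1,\dots,e_{d^2}$ does not depend on $i$. It therefore suffices to show that, for every fixed list, at most $d^2/8$ choices of $i$ give an incorrect verdict.

Fix a cover by at most $n$ rectangles. The positions whose entries lie in a given 1-rectangle form a clique. Among them, the verdict is incorrect exactly outside $\mathrm{Split}(G)$, so at most $2d$ times. The positions whose entries lie in a given 0-rectangle form an independent set. Among them, the verdict is incorrect exactly inside $\mathrm{Split}(G)$, so at most $4d$ times.

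Every entry lies in some rectangle. The number of incorrect positions is thus at most $4dn=d^2/8$. ∎

### Proof of Lemma 5.5

We choose the panels one at a time. Give $e\in E$ the weight $3^j$, where $j$ is the number of panels chosen so far that are incorrect on $e$. Let $\mu$ be the distribution proportional to these weights.

Draw random panels as in Lemma 5.4 until one is incorrect on a set of $\mu$-measure at most $1/4$, and choose that panel. We can check this condition exactly, with polynomially many membership queries. By Lemma 5.4 and Markov's inequality, each attempt succeeds with probability at least $1/2$.

Each chosen panel multiplies the total weight by at most $3/4+3\cdot(1/4)=3/2$. Suppose that at least $T/2$ of the $T$ panels are incorrect on some entry. Then $3^{T/2}\le|E|(3/2)^T$, and so
$$|E|\ge(4/3)^{T/2}>2^{T/5},$$
contrary to the assumption. Hence a strict majority is correct on every entry. ∎

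### Proof of Proposition 6.2

**Sizes.** Since $d\ge32$, we have $T\ge100$, and hence $2^{T/10}\ge T$. Also $2^{T/10}\ge sd^2$. Every set $Z_t$ has at most $(d^2-1)T+1\le d^2T$ elements. Therefore
$$1\le|E_t|\le sd^2T\le2^{T/5},$$
and Lemma 5.5 applies in every iteration. By downward induction on $t$, the columns of $E_t$ and the words in $Z_t$ have length at most $m-t$. So all queried words have length at most $m$, and the expected running time is polynomial.

**Agreement.** We claim that every prefix $x$ of a word in $S$ leads to the state $(|x|,\pi(x))$. This holds for $\varepsilon$. Suppose that it holds for $x$, with $|x|=t$, and that $xa$ is also such a prefix. For each $z\in Z_{t+1}$, the entry $(x,az)$ belongs to $E_t$. By (1) and the correctness of $\mathcal C_t$,
$$\Phi_{t,az}(\pi(x))=L(xaz)=\pi(xa)(z).$$
This proves the claim. Since $\pi(x)(\varepsilon)=L(x)$, the automaton is correct on all these prefixes, which include the original words of $S$.

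**Counting.** Let $\mathcal H_s$ consist of the profile automata of all sequences $\mathcal C_0,\dots,\mathcal C_{m-1}$ in which each $\mathcal C_t$ has $T$ panels with entries from $A^t\times A^{\le m-t}$. For fixed $L$, the committees determine the automaton, because Split is deterministic.

Put $k=|A|$. There are at most $(k+1)^m$ choices for an entry of $\mathcal C_t$. So there are at most $d^2(k+1)^{md^2}\le(k+1)^{2md^2}$ choices for a panel. With $mT$ panels in all,
$$\log|\mathcal H_s|\le2m^2d^2T\log(k+1).$$
Substituting $d$ and $T$ gives the stated bound. ∎

### Proof of Theorem 6.3

Draw $s$ random tests and run Algorithm 1 on them. The family $\mathcal H_s$ does not depend on the tests. A fixed member with error above $\eta$ agrees with $L$ on all $s$ tests with probability at most $e^{-\eta s}$. By Proposition 6.2 and a union bound, the learner fails with probability at most $|\mathcal H_s|e^{-\eta s}$.

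Put $b=n^2m^2\log(|A|+1)/\eta$. The failure probability is at most $\delta$ for
$$s=\bigl\lceil c\,\bigl(b\log(2b)+\eta^{-1}\log(1/\delta)\bigr)\bigr\rceil,$$
where $c$ is a sufficiently large absolute constant. The running time and the evaluation time are polynomial for this $s$. ∎

### Proof of Theorem 6.5

Let $L=\mathrm{tr}(\mathcal M)$. By Proposition 4.2(3), $\mathrm{cov}(L)\le2n+1$. One query to $\mathcal M$ answers a membership query for $L$.

Draw $s$ input words, extend them to length $m$, and obtain their traces. For every prefix $w\,(i,o)$ of one of these traces and every $o'\in O$, put $w\,(i,o')$ into $S$. Run Algorithm 1 with size bound $2n+1$ and sample bound $s'=sm|O|$.

Turn the resulting automaton into a Mealy machine $\mathcal H$ as follows. Fix an order on $O$. In a state $(t,p)$ with $t<m$, on input $i$, output the first $o$ whose $(i,o)$-successor is accepting, and move to that successor. If there is no such $o$, use the first element of $O$. At level $m$, stay in place and give a fixed output.

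Along each sampled trace, the automaton accepts the correct next output and rejects all others. By induction on the length of a prefix, $\mathcal H$ reproduces every sampled trace.

The machine $\mathcal H$ is determined by a member of $\mathcal H_{s'}$. As in the previous proof, its error exceeds $\eta$ with probability at most $|\mathcal H_{s'}|e^{-\eta s}$. Since $\log|\mathcal H_{s'}|$ grows only logarithmically in $s$, a polynomial $s$ makes this at most $\delta$. ∎

### Proof of Theorem 7.1

In this proof, $L$ and all hypotheses take values in $\{-1,1\}$. Choose an integer $J=O(\log(2/\eta))$ with $4(J+1)2^{-J}\le\eta/2$. The learner runs for $r=\lceil4(J+1)\ln(2/\eta)\rceil$ rounds.

Following [11], it maintains a score $\sigma\colon A^{\le m}\to\{-J,\dots,J\}$, initially zero. Each round produces a profile automaton $H$ and replaces $\sigma$ by $\sigma+H$, clipped to $[-J,J]$. The score of a word is computed by running the stored automata. The *margin* of $w$ is $u(w)=\sigma(w)L(w)$.

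**One round.** For $0\le j\le J$, put $U_j=\{w\mid u(w)\le j\}$. For $c\in\{-1,1\}$, let $h_{j,c}(w)$ be the sign of $\sigma(w)$ if $|\sigma(w)|>j$, and $c$ otherwise. The set of words on which $h_{j,c}$ is wrong is
$$W_{j,c}=\{w\mid u(w)<-j\}\ \cup\ \{w\mid |u(w)|\le j,\ L(w)\ne c\}.$$
Thus $W_{j,1}\cup W_{j,-1}=U_j$.

Request $s$ counterexamples to each $h_{j,c}$. If the teacher answers "yes", return that hypothesis. Otherwise, run Algorithm 1 on all $s'=2(J+1)s$ counterexamples to obtain $H$.

Except with probability $2(J+1)|\mathcal H_{s'}|e^{-s/12}$, the error of $H$ conditioned on each $W_{j,c}$ is at most $1/12$. A polynomial $s$ makes this probability at most $\delta/r$. Assume from now on that all rounds succeed. Then, in each round,
$$D\{w\in U_j\mid H(w)\ne L(w)\}\le D(U_j)/6\qquad(0\le j\le J).\tag{2}$$

**Progress.** For integers $-J\le u\le J$, define
$$g(u)=2^{-\max(u,0)},\qquad\varphi(u)=\begin{cases}2^{-u}&\text{if }u\ge0,\\1-u&\text{if }u<0.\end{cases}$$
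Then $\varphi\le(J+1)g$. As a function of $w$, the weight $g$ equals $\sum_{j=0}^{J-1}2^{-j-1}\mathbf 1_{U_j}+2^{-J}\mathbf 1_{U_J}$. So (2) gives
$$\mathbb E_D[g\cdot\mathbf 1_{H\ne L}]\le\mathbb E_D[g]/6.$$

If $H$ is wrong on $w$, then $\varphi$ rises by at most $g$. If $H$ is right and $u<J$, then $\varphi$ falls by at least $g/2$. If $H$ is right and $u=J$, then $\varphi$ is unchanged and $g=2^{-J}$. In every case, the change of $\varphi$ is at most
$$-g/2+(3g/2)\mathbf 1_{H\ne L}+2^{-J}.$$
Its expectation is therefore at most $-\mathbb E_D[g]/4+2^{-J}$. Writing $\Psi_t$ for $\mathbb E_D[\varphi]$ after $t$ rounds, we obtain
$$\Psi_0=1,\qquad\Psi_{t+1}\le\Bigl(1-\frac1{4(J+1)}\Bigr)\Psi_t+2^{-J}.$$
Hence $\Psi_r\le e^{-r/(4(J+1))}+4(J+1)2^{-J}\le\eta$.

The learner returns $h_{0,1}$ for the final score. This hypothesis can be wrong only where $u\le0$, and there $\varphi\ge1$. So its error is at most $\Psi_r\le\eta$.

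For uniform $D$, take $\eta=\tfrac12(|A|+1)^{-m}$. Every word of $A^{\le m}$ then has probability greater than $\eta$, so the hypothesis is correct on all of them. ∎
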